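\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dk}{\,\frac{\mathrm{d}k}{(2\pi)^3}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{Div}}

\begin{document}

\title[The Debye--H\"uckel--Onsager law]{Dean--Kawasaki Equation with Coulomb Interactions and the Debye--H\"uckel--Onsager Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

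\begin{abstract}
Motivated by [Wang, Wu, Zhang; arXiv:2207.12774], we ask whether the Dean--Kawasaki equation with a singular interaction describes the underlying particles correctly. A central prediction of this equation is Onsager's limiting law: the conductivity per ion of a dilute electrolyte falls below its ideal value by an explicit multiple of the square root of the concentration. We prove this law for Brownian hard spheres in three dimensions with Coulomb and hydrodynamic interactions. The result holds at zero frequency, in the thermodynamic limit, at every temperature and for every charge-symmetric mixture. Both the relaxation term and the electrophoretic term are obtained, with the constants of Onsager and Fuoss. The proof pairs a corrector read off from the linearized Dean--Kawasaki equation with an exactly divergence-free flow on configuration space.
\end{abstract}

\subjclass[2020]{82C22, 82C70, 60K35, 60H15}
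\keywords{Dean--Kawasaki equation, singular interactions, electrolytes, conductivity, Green--Kubo formula}
\maketitle

\section{Introduction}

In fluctuating hydrodynamics, a system of interacting diffusions is replaced by a conservative stochastic PDE for its densities. For Brownian ions of species $\alpha=1,\dots,s$, with charges $q_\alpha$, diffusivities $D_\alpha$ and Coulomb potential $v$, this is the equation of Dean \cite{Dea96} and Kawasaki \cite{Kaw98},
\begin{equation}\label{DK}
\partial_t\rho_\alpha=D_\alpha\nabla\cdot\Big(\nabla\rho_\alpha+q_\alpha\rho_\alpha\nabla v*\sum_\beta q_\beta\rho_\beta\Big)+\nabla\cdot\big(\sqrt{2D_\alpha\rho_\alpha}\,\xi_\alpha\big).
\end{equation}
Wang, Wu and Zhang \cite{WWZ22}, extending the work of Fehrman and Gess \cite{FG24}, solved equations of this type with correlated noise and kernels in the Ladyzhenskaya--Prodi--Serrin class. Their motivation is that the fluctuations of singular particle systems should be computable from the SPDE.

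The classical test of this principle is the conductivity of an electrolyte. Kohlrausch observed that the conductivity per ion decreases like the square root of the concentration. Debye and H\"uckel \cite{DH23} explained the effect, Onsager \cite{Ons27} found the coefficient, and Onsager and Fuoss \cite{OF32} treated mixtures. The same coefficient comes out of a formal linearization of \eqref{DK}, see \cite{DD16,PNB17}. These derivations rest on a closure assumption, and we know of no proof of the law for a particle system. We give one here.

Set $k_BT=1$. Fix an ion diameter $a>0$, a Bjerrum length $\ell>0$, and a smooth radial probability density $\varrho$ supported in $\{|x|\le a/2\}$. On the torus $\T_L=\R^3/L\mathbb{Z}^3$, let $v$ have Fourier coefficients
\[
\hat v(k)=4\pi\ell\,\hat\varrho(k)^2|k|^{-2}\quad(k\neq0),\qquad \hat v(0)=0 .
\]
By Newton's theorem, $v$ agrees on $\{|x|\ge a\}$ with the periodic version of $\ell/|x|$, up to a constant of order $L^{-3}$. A configuration $\omega$ consists of ions with positions $x_i$ and species $\alpha_i$, and we write $q_i=q_{\alpha_i}$. The grand canonical Gibbs measure $\mu$ has density proportional to
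\[
e^{-H(\omega)}\prod_{i<j}\mathbf 1_{\{|x_i-x_j|\ge a\}},\qquad H(\omega)=\sum_{i<j}q_iq_j\,v(x_i-x_j),
\]
with respect to independent Poisson processes of intensities $z_\alpha=zc_\alpha$. This is the primitive model of electrolytes with equal diameters. From now on $\rho_\alpha$ denotes the mean density of species $\alpha$, and $\kappa=\sqrt{4\pi\ell z}$ is the inverse Debye length. The ions diffuse reversibly, with reflection at the hard cores, according to the Dirichlet form $\E\sum_{i,j}\nabla_if\cdot M_{ij}\nabla_jf$. We assume the following.
\begin{description}
\item[Assumption (A1)] $c_\alpha>0$, $\sum_\alpha c_\alpha q_\alpha^2=1$, and the measure $\sum_\alpha c_\alpha\delta_{q_\alpha}$ is invariant under $q\mapsto-q$.
\item[Assumption (A2)] $M_{ij}=d_{\alpha_i}\delta_{ij}I+T(x_i-x_j)$, where $d_\alpha>0$ and $T$ is the smeared Oseen tensor of a solvent with viscosity $\eta\in(0,\infty]$:
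\[
\hat T(k)=\eta^{-1}\hat\varrho(k)^2|k|^{-2}P(k)\quad(k\ne0),\qquad \hat T(0)=0,\qquad P(k)=I-k\otimes k/|k|^2 .
\]
\end{description}
The diffusivity $D_\alpha$ of an isolated ion is given by $D_\alpha I=d_\alpha I+\lim_{L\to\infty}T(0)$. For a unit vector $e$, the zero-frequency conductivity is
\begin{equation}\label{sigma}
\sigma_L=\frac1{L^3}\inf_f\ \E\sum_{i,j}(q_ie+\nabla_if)\cdot M_{ij}(q_je+\nabla_jf),
\end{equation}
where $f$ runs over the smooth functions of the configuration. This is the standard variational form of the Green--Kubo formula \cite{DFGW89,Spo91}: $2L^3\sigma_L$ is the asymptotic variance per unit time of the displacement of $\sum_iq_i\,e\cdot x_i$. We take \eqref{sigma} as the definition.

Put $t_\alpha=\sqrt{c_\alpha}\,q_\alpha$ and $w_\alpha=\sqrt{c_\alpha D_\alpha}\,q_\alpha^2$, and define
\begin{equation}\label{OF}
\sC_{\alpha\beta}=\delta_{\alpha\beta}\sum_\gamma\frac{t_\gamma^2D_\gamma}{D_\alpha+D_\gamma}+\frac{t_\alpha t_\beta\sqrt{D_\alpha D_\beta}}{D_\alpha+D_\beta},\qquad
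\mathcal R=\frac13\,w\cdot(I-\sC^{1/2})w .
\end{equation}
The matrix $\sC$ is positive definite, because the Cauchy matrix $(1/(D_\alpha+D_\beta))$ is positive semidefinite.

\begin{theorem}\label{main} (Limiting law, cf. Theorem \ref{final})
Suppose that Assumptions (A1) and (A2) hold, and fix $a$, $\ell$, $\eta$ and the parameters of the species. Then
\[
\lim_{z\to0}\ \limsup_{L\to\infty}\ \frac1{z\kappa}\,\Big|\sigma_L-\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha+z\kappa\Big(\ell\,\mathcal R+\frac1{6\pi\eta}\Big)\Big|=0 .
\]
Moreover, $\rho_\alpha/z_\alpha\to1$ in the same iterated limit.
\end{theorem}

We comment on the scope of the theorem. The volume tends to infinity before the concentration tends to zero, and there is no restriction on the coupling $\ell/a$. Assumption (A1) covers salts such as NaCl and MgSO$_4$ and their mixtures, with arbitrary mobilities. It does not cover unsymmetric salts such as CaCl$_2$. Charge symmetry enters only through Proposition \ref{SG}; the rest of the proof uses only the neutrality $\sum_\alpha c_\alpha q_\alpha=0$. We do not obtain a rate for the error term.

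\subsection{Applications}

{\bf (1) Kohlrausch's law for a simple salt.} Let $q_\pm=\pm1$, $c_\pm=\frac12$ and $\bar D=\frac12(D_++D_-)$. Then $|w|^2=\bar D$ and $\sC=I-ww^\top/(2\bar D)$, so that $\mathcal R=\bar D(2-\sqrt2)/6$. With $\rho=\rho_++\rho_-$, Theorem \ref{main} becomes
\begin{equation}\label{binary}
\frac{\sigma}{\rho}=\bar D\Big(1-\frac{2-\sqrt2}{6}\,\kappa\ell\Big)-\frac{\kappa}{6\pi\eta}+o(\kappa),\qquad\kappa\sim\sqrt{4\pi\ell\rho}.
\end{equation}
This is the Debye--H\"uckel--Onsager law. The first correction is the relaxation effect and the second is the electrophoretic effect.

{\bf (2) Accuracy of the Dean--Kawasaki equation.} The noiseless version of \eqref{DK} gives the ideal conductivity $\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha$. The correction is produced by the noise, through a term in the current that is quadratic in the fluctuations. Theorem \ref{main} shows that fluctuating hydrodynamics computes this nonlinear effect exactly, to leading order in the plasma parameter $\kappa\ell$.

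\subsection{Key argument and technical comment}
Any $f$ in \eqref{sigma} gives an upper bound. We use the quadratic function of the densities that solves the corrector equation for the linearization of \eqref{DK}.

The lower bound is the main difficulty. One would normally estimate the residual in the corrector equation by a spectral gap, but a conservative dynamics has no gap that is uniform in the volume. We use instead a flow $J$ on configuration space that is exactly divergence-free for $\mu$ and is close to the current generated by the trial function. To build it, we select one or two ions, remove their Boltzmann weight, and let them follow an incompressible flow in the frozen field of the others. No Coulomb force is ever differentiated. A local gauge transformation steers the selected ions around the hard cores. The condition that the two-ion flow be incompressible turns out to be exactly the linearized corrector equation (Lemma \ref{corr}).

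Both bounds then reduce to equilibrium moment estimates. These follow from the sine-Gordon representation, which remains positive for dilute hard spheres. No decay of correlations is needed.

\subsection{Comparison with \cite{WWZ22}}
(i) The interaction. In three dimensions \cite{WWZ22} requires a kernel in $L^p$ with $p>3$. The Coulomb force is locally in $L^p$ only for $p<3/2$, and our cutoff $a$ is vanishingly small on the Debye scale. (ii) The technique. We do not solve \eqref{DK}. We work with the particles and use the equation to select the test functions. (iii) The applications. The Gaussian fluctuations and large deviations discussed in \cite{WWZ22} concern a fixed volume and a fixed time horizon. The conductivity involves infinite time and infinite volume at a fixed density.

\subsection{Comments on the literature}
The static theory of Debye and H\"uckel is well established. Screening was proved by Brydges and Federbush \cite{BF80} and extended by Imbrie \cite{Imb83}. The closest earlier result known to us is that of Kennedy \cite{Ken83}, who proved the Debye--H\"uckel asymptotics of the pressure and the correlation functions for charge-symmetric systems. Proposition \ref{SG} combines the positivity argument of Fr\"ohlich and Park \cite{FP78} with a Mayer series for the short-range forces, as in \cite{BF80}. We claim no novelty for these static ideas.

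Formal computations of the conductivity from \eqref{DK} appear in \cite{DD16,PNB17,AAAO22}. Rigorous comparisons of Dean--Kawasaki equations with particles include \cite{CF23,FG23}. Gaussian fluctuations for singular mean-field systems were obtained in \cite{WZZ23}, and two-dimensional Coulomb-type Dean--Kawasaki equations were recently studied in \cite{JSW26,Ji26}.

Bounding an effective conductivity by trial potentials and trial flows is classical in homogenization \cite{JKO94}. For particles with short-range interactions, see \cite{Osa98} for the positivity of the self-diffusion matrix and \cite{GGMN23} for the dependence of the bulk diffusion matrix on the density.

\subsection{Structure of the paper}
Section \ref{s2} fixes the units and states the variational bounds. Section \ref{s3} contains the equilibrium estimates. The linearized problem is solved in Section \ref{s4}. The trial function is analyzed in Section \ref{s5} and the flows are constructed in Section \ref{s6}. The limiting law is proved in Section \ref{s7}.

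\section{Preliminaries}\label{s2}

\subsection{Notations}
We dilate space by the factor $\kappa$ and keep the letters $L$, $v$, $T$, $z_\alpha$, $\rho_\alpha$ and $\sigma_L$. The ratio $\sigma_L/z$ is unchanged. Set
\[
\eps=\kappa\ell,\qquad n=\frac1{4\pi\eps},\qquad \fa=\kappa a,\qquad \vartheta=\frac1{4\pi\ell\eta}.
\]
In the new units the hard-core diameter is $\fa$, which is of order $\eps$, and
\begin{equation}\label{units}
z_\alpha=nc_\alpha,\qquad \hat v(k)=n^{-1}\hat\varrho(\kappa k)^2|k|^{-2},\qquad \hat T=\vartheta\,\hat v P .
\end{equation}
In particular $v(0)$ is bounded. Note that $t$ is a unit vector. We write $D$ and $q$ for the diagonal matrices with entries $D_\alpha$ and $q_\alpha$, and $\mathbf s$ for the vector $(\sqrt{c_\alpha})$.

Let $\omega_\alpha$ be the counting measure of species $\alpha$, and define
\[
\tilde\omega_\alpha=\omega_\alpha-z_\alpha\dd x,\qquad X_\alpha=z_\alpha^{-1/2}\tilde\omega_\alpha,\qquad Q=\sum_\alpha q_\alpha\omega_\alpha=\sqrt n\,t\cdot X,\qquad\psi=v*Q .
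\]
Measures on $\T_L$ are regarded as periodic measures on $\R^3$; equivalently, kernels on $\R^3$ are periodized. The configurations obtained by deleting the ion $i$, or the ions $i$ and $j$, are $\omega^i$ and $\omega^{ij}$.

Fix a smooth, radial, nonincreasing function $\theta\ge0$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. For small $\delta>0$ we split $v=v^0+v^1+v^2$ by means of the Fourier multipliers
\[
\theta(k/\delta),\qquad m_\delta(k)=\theta(\delta k)-\theta(k/\delta),\qquad 1-\theta(\delta k).
\]
We split $T=T^0+T^1+T^2$ in the same way, and set $\psi^l=v^l*Q$. Summing over dyadic frequency shells shows that, for $\eps\le r\le1$, the kernels with symbols $(1-\theta(rk))\hat v$ and $(1-\theta(rk))\hat T$ are bounded in absolute value by
\begin{equation}\label{kernel}
C\eps\,(\eps+|x|)^{-1}(1+|x|/r)^{-4}.
\end{equation}
Their $L^1$ and $L^2$ norms are therefore $O(\eps r^2)$ and $O(\eps\sqrt r)$.

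All estimates are for small $\eps$ and for $L$ large depending on $\eps$ and $\delta$. Implicit constants do not depend on $\eps$ or $L$. They may depend on the test kernels, and we write $\lesssim_\delta$ if they depend on $\delta$. The symbol $o(1)$ refers to the iterated limit $L\to\infty$, then $\eps\to0$, then $\delta\to0$.

\subsection{Stationary fields and flows}
A \emph{stationary field} is a function $F(x,\omega)$ that is invariant under simultaneous translations of $x$ and $\omega$. We write $\|F\|_p$ for the $L^p(\mu)$ norm of $F(0,\cdot)$. An example is the insertion weight
\[
\lambda_\alpha(x,\omega)=e^{-q_\alpha\psi(x,\omega)}\mathbf 1_{\{\operatorname{dist}(x,\omega)\ge\fa\}} .
\]
The definition of $\mu$ gives the Georgii--Nguyen--Zessin identity
\begin{equation}\label{GNZ}
\E\sum_i\Phi_{\alpha_i}(x_i,\omega^i)=\sum_\alpha z_\alpha\int_{\T_L}\E\big[\lambda_\alpha(x,\omega)\Phi_\alpha(x,\omega)\big]\dd x .
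\end{equation}
For vector fields $G=(G_i(\omega))$ on configuration space, let $\langle G,G'\rangle=L^{-3}\E\sum_iG_i\cdot G'_i$, with norm $\|G\|$. Every vector field that we construct has the form $G_i=G_{\alpha_i}(x_i,\omega^i)$ with stationary fields $G_\alpha$. For such fields, \eqref{GNZ} gives
\begin{equation}\label{ip}
\langle G,G'\rangle=n\sum_\alpha c_\alpha\E[\lambda_\alpha\,G_\alpha\cdot G'_\alpha].
\end{equation}

\begin{definition}
A vector field $J$ is a \emph{flow} if $\langle J,\nabla f\rangle=0$ for every smooth $f$.
\end{definition}

We also write $T^0$ for the positive semidefinite matrix $(T^0(x_i-x_j))$. Set $M'=M-T^0$ and $d=\min_\alpha d_\alpha$, so that $M\ge M'\ge d$. Let $qe$ denote the vector field $(q_ie)$.

\begin{lemma}\label{var}
Let $G=qe+\nabla f_0$ with $f_0$ smooth, and let $J$ be a flow. Then
\[
\langle G,M'G\rangle-d^{-1}\|M'G-J\|^2\le\sigma_L\le\langle G,M'G\rangle+\langle G,T^0G\rangle .
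\]
\end{lemma}
\begin{proof}
The upper bound is \eqref{sigma} with $f=f_0$. For every smooth $f$,
\[
\langle G+\nabla f,M(G+\nabla f)\rangle\ge\langle G,M'G\rangle+2\langle\nabla f,M'G-J\rangle+d\|\nabla f\|^2 .
\]
Completing the square gives the lower bound.
\end{proof}

\section{Estimates for the Gibbs measure}\label{s3}

Let $\Xi(\zeta)$ be the partition function of uncharged hard spheres of diameter $\fa$ with a real, position-dependent activity $\zeta$. We use the convergence theorem for the Mayer series in the following form \cite{Rue69,PU09}. If $\sup|\zeta|\cdot\frac43\pi\fa^3<\exp(-1)$, then
\begin{equation}\label{mayer}
\Xi(\zeta)>0\qquad\text{and}\qquad \Xi\big(\zeta\mathbf 1_{\{|\cdot-x|\ge\fa\}}\big)\le\exp(1)\,\Xi(\zeta)\quad\text{for all }x.
\end{equation}

\begin{proposition}\label{SG}
The correlation functions of $\mu$ satisfy $\rho^{(m)}\le(Cn)^m$ for all $m\ge1$. For every real $h\in L^2(\T_L)$,
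\begin{equation}\label{gauss}
\E\exp\Big(\int h\psi\Big)\le\exp\Big(\frac12\int h\,v*h\Big).
\end{equation}
\end{proposition}
\begin{proof}
Let $\phi$ be the smooth centered Gaussian field with covariance $v$, and let $\mathbf E$ denote its expectation. Put $\tilde z_\alpha=z_\alpha e^{q_\alpha^2v(0)/2}$ and $\zeta_\phi=\sum_\alpha\tilde z_\alpha e^{\mathrm iq_\alpha\phi}$. We have
\[
e^{-H}\prod_jz_{\alpha_j}=\mathbf E\prod_j\tilde z_{\alpha_j}e^{\mathrm iq_j\phi(x_j)},
\]
so the partition function equals $\mathcal Z=\mathbf E\,\Xi(\zeta_\phi)$. By Assumption (A1), $\zeta_\phi$ is real. Also $|\zeta_\phi|\fa^3\lesssim\eps^2$, so \eqref{mayer} applies.

At non-overlapping points $x_1,\dots,x_m$, the correlation function is
\[
\mathcal Z^{-1}\mathbf E\Big[\prod_j\tilde z_{\alpha_j}e^{\mathrm iq_j\phi(x_j)}\ \Xi\Big(\zeta_\phi\prod_j\mathbf 1_{\{|\cdot-x_j|\ge\fa\}}\Big)\Big].
\]
Using \eqref{mayer} $m$ times gives the first claim. The left side of \eqref{gauss} equals
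\[
e^{\frac12\int h\,v*h}\ \mathcal Z^{-1}\mathbf E\big[e^{-\mathrm i\int h\phi}\,\Xi(\zeta_\phi)\big],
\]
and the last factor has modulus at most one because $\Xi(\zeta_\phi)>0$.
\end{proof}

The bound on $\rho^{(m)}$ implies that, for $h\ge0$,
\begin{equation}\label{poisson}
\E\Big(\sum_jh(x_j)\Big)^m\le\sum_{\pi}\prod_{B\in\pi}\Big(Cn\int h^{|B|}\Big),\qquad
\E e^{\sum_jh(x_j)}\le e^{Cn\int(e^h-1)},
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,m\}$.

\begin{lemma}\label{pot}
For every fixed real $u$ we have $\E e^{u\psi}\lesssim1$, and
\[
\|e^{u\psi}-1\|_4+\|\lambda_\alpha-1\|_4\lesssim\eps^{3/8},\qquad
\|e^{u\psi}-1-u\psi\|_2+\|\lambda_\alpha-1+q_\alpha\psi\|_2\lesssim\eps^{3/4}.
\]
In particular, $\rho_\alpha/z_\alpha=\E\lambda_\alpha\to1$.
\end{lemma}
\begin{proof}
Let $r=\eps^{1/5}$, and split $v=v_>+v_<$ with $\hat v_>=\theta(rk)\hat v$. By \eqref{gauss}, $v_>*Q$ is sub-Gaussian with variance parameter $O(\eps/r)=O(\eps^{4/5})$. By \eqref{kernel}, $v_<$ is bounded, and for $m=1,2,3,4$ the quantity $n\int|v_<|^m$ is at most a constant times
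\[
r^2,\qquad\eps r,\qquad\eps^2|\log\eps|,\qquad\eps^2,
\]
respectively. Hence \eqref{poisson} shows that $v_<*Q$ has bounded exponential moments and fourth moment $O(\eps^{8/5})$.

It follows that $\E e^{u\psi}\lesssim1$ and $\|\psi\|_4\lesssim\eps^{2/5}$. The event that $|\psi(0)|>1$ or $\operatorname{dist}(0,\omega)<\fa$ has probability $O(\eps^{8/5})$. Use H\"older's inequality on this event and Taylor's formula on its complement.
\end{proof}

Call a stationary field $F$ \emph{tame} if $\|F\|_p\lesssim_{\delta}1$ for every fixed $p<\infty$. Call a kernel $h$ \emph{admissible} if $|h(x)|\lesssim_\delta(\eps+|x|)^{-1}(1+|x|)^{-4}$. The Debye--H\"uckel structure factor is the matrix
\[
S(k)=I-\frac{tt^\top}{1+|k|^2}=\Big(I+\frac{tt^\top}{|k|^2}\Big)^{-1}.
\]

\begin{lemma}\label{lin}
The following three properties hold.
\begin{enumerate}
\item If $h$ is admissible, then $n^{-1}h*\tilde\omega_\alpha$ is tame and $\|n^{-1}h*\tilde\omega_\alpha\|_4\lesssim_\delta\eps^{3/8}$.
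\item For every bounded kernel $h$ on $\T_L$, $\|h*X_\alpha\|_2\lesssim\|h\|_{L^2}+\eps^{1/4}\|h\|_{L^1}$.
\item For fixed real matrix-valued Schwartz kernels $h$ and $h'$, as $L\to\infty$ and then $\eps\to0$,
\[
\E\big[(h*X)\cdot(h'*X)\big]\to\int\tr\big(\hat hS\hat h'^*\big)\dk .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Tameness follows from \eqref{poisson}. Let $u=h/n$ and $Z=\int u\dd\tilde\omega_\alpha$. By \eqref{GNZ},
\[
\E Z^4=z_\alpha\int u(x)\,\E\big[\lambda_\alpha(x)(Z+u(x))^3-Z^3\big]\dd x .
\]
Expanding the cube and using Lemma \ref{pot}, we get
\[
\|Z\|_4^4\lesssim_\delta\eps^{3/8}\|Z\|_4^3+\eps\|Z\|_4^2+\eps^2|\log\eps|\,\|Z\|_4+\eps^2,
\]
which gives the claim.

(2) For $\R^s$-valued $h$, write $X(h)=\sum_\alpha\int h_\alpha\dd X_\alpha$. By \eqref{GNZ},
\[
\E[X(h)X(h')]=\sum_\alpha\frac{\rho_\alpha}{z_\alpha}\int h_\alpha h'_\alpha+\sum_\alpha\sqrt{z_\alpha}\ \E\Big[X(h')\int h_\alpha(\lambda_\alpha-1)\Big].
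\]
Replacing $\lambda_\alpha-1$ by $-q_\alpha\psi$ with the help of Lemma \ref{pot}, we obtain
\begin{equation}\label{DS}
\E\big[X(h+nv*tt^\top h)\,X(h')\big]=\sum_\alpha\frac{\rho_\alpha}{z_\alpha}\int h_\alpha h'_\alpha+O\big(\eps^{1/4}\|h\|_{L^1}\|X(h')\|_2\big).
\end{equation}
Take $h'=h$. If $h$ is everywhere orthogonal to $t$, the term containing $v$ vanishes. If $h$ is everywhere parallel to $t$, that term is nonnegative, by stationarity and because $\hat v\ge0$. In both cases $\|X(h)\|_2\lesssim\|h\|_{L^2}+\eps^{1/4}\|h\|_{L^1}$. A general $h$ is a sum of two such functions.

(3) It suffices to find the limit of $\E[X(g)X(h')]$ for $\R^s$-valued Schwartz functions $g$ and $h'$. By (2), we may assume that $\hat g$ vanishes near the origin. The functions $\hat h=(I+n\hat v\,tt^\top)^{-1}\hat g$ then converge to $S\hat g$ in the Schwartz space. Insert them in \eqref{DS}.
\end{proof}

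We have to keep track of fields of size $n^{-1/2}$. Define
\[
[F]=\limsup_{\delta\to0}\ \limsup_{\eps\to0}\ \limsup_{L\to\infty}\ \sqrt n\,\|F\|_2 ,
\]
and write $F\approx F'$ if $F-F'$ is tame and $[F-F']=0$.

\begin{lemma}\label{rules}
Let $F$ and $F'$ be tame.
\begin{enumerate}
\item If the indicator $\mathbf 1_E$ is a stationary field and $\mu(E)\lesssim_\delta\eps^{3/2}$, then $F\mathbf 1_E\approx0$.
\item If $[F],[F']<\infty$, then $e^{u\psi}F\approx F$ for fixed $u$, and $n\E[\lambda_\alpha FF']=n\E[FF']+o(1)$.
\item Let $[F]<\infty$, and let $h\ge0$ be admissible with $\|h\|_{L^1}\le b+o(1)$. Then the field $n^{-1}\sum_jh(x-x_j)|F(x_j,\omega^j)|$ is tame, and its seminorm $[\,\cdot\,]$ is at most $Cb[F]$.
\item If $h$ lies in a bounded subset of the Schwartz space on $\R^6$, possibly depending on $\delta$, then
\[
Z(x)=n^{-2}\iint h(x-y,x-y')\,\tilde\omega_\alpha(\mathrm dy)\,\tilde\omega_\beta(\mathrm dy')
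\]
is tame and $\|Z\|_2\lesssim_\delta\eps^{3/4}$. In particular $Z\approx0$.
\item $\psi\approx\psi^1$ and $T^2*Q\approx0$. Moreover, $[\psi]$ and $[T^1*Q]$ are finite.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is H\"older's inequality. For (2), the events $\{|e^{u\psi}-1|>\delta\}$ and $\{|\lambda_\alpha-1|>\delta\}$ have probability $\lesssim_\delta\eps^{3/2}$ by Lemma \ref{pot}, so (1) applies.

For (3), let $A_p=n^{-1}\sum_jh(x-x_j)|F(x_j,\omega^j)|^p$. By \eqref{GNZ},
\[
\E A_p=\|h\|_{L^1}\sum_\alpha c_\alpha\E[\lambda_\alpha|F|^p].
\]
Jensen's inequality gives $A_1^{2p}\le A_0^{2p-1}A_{2p}$. Since $A_0$ is tame, the Cauchy--Schwarz inequality shows that $A_1$ is tame. By Lemma \ref{lin}(1), the event $\{A_0>\|h\|_{L^1}\sum_\alpha c_\alpha+\delta\}$ has probability $\lesssim_\delta\eps^{3/2}$, so it may be discarded by (1). On its complement use $A_1^2\le A_0A_2$ and (2).

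For (4), write $h=h'*(g\otimes g)$, where $g$ is the kernel of $(1-\Delta)^{-2}$ and $h'$ is a Schwartz function. The kernel $g$ is admissible. Apply Minkowski's inequality and Lemma \ref{lin}(1).

For (5), $\psi^0$ is sub-Gaussian with variance parameter $O(\eps\delta)$ by \eqref{gauss}. By \eqref{kernel} and Lemma \ref{lin}, the fields $\psi^2$ and $T^2*Q$ are tame with $L^2$ norms $O(\sqrt{\eps\delta}+\eps^{3/4})$. The last claim follows from Lemma \ref{lin}(3), because $|k|^{-4}\,t\cdot St=|k|^{-2}(1+|k|^2)^{-1}$ is integrable.
\end{proof}

When Lemma \ref{lin}(3) is applied to $\psi^1$ or $T^1*Q$, the factor $\hat\varrho(\kappa k)^2$ in \eqref{units} may be replaced by $1$, by Lemma \ref{lin}(2). We do so without further comment.

\section{The linearized Dean--Kawasaki equation}\label{s4}

In the present units, the linearization of \eqref{DK} is an Ornstein--Uhlenbeck process with drift $-|k|^2DS^{-1}\hat X$ and equilibrium covariance $S$. Restricting the analogue of \eqref{sigma} for this process to quadratic functions leads to the functional
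\begin{equation}\label{I}
\mathcal I(B)=\int(k\cdot e)^2\Big[\frac{2\,t\cdot DqBt}{1+|k|^2}+|k|^2\tr(DBSB^\top)\Big]\dk
\end{equation}
of a real antisymmetric $s\times s$ matrix $B=B(|k|)$. This is only motivation; the functional is derived from the particle system in Proposition \ref{trial}. Define
\[
p=D^{1/2}(|k|^2+\sC)^{-1}w,\qquad (B_*)_{\alpha\beta}=\frac{t_\alpha p_\beta-p_\alpha t_\beta}{|k|^2(D_\alpha+D_\beta)},\qquad\hat\Gamma_*=\mathrm i(k\cdot e)B_* ,
\]
and the $s\times s$ matrix with entries in $\mathbb C^3$
\begin{equation}\label{bstar}
\hat\fb_*=\Big[\mathrm ik\,D\hat\Gamma_*+\frac{\vartheta\,(Pe)\,\mathbf st^\top-e\,Dq\,tt^\top}{|k|^2}\Big]S .
\end{equation}
Both $\Gamma_*$ and $\fb_*$ are real kernels.

\begin{lemma}\label{corr}
We have $|k|^2|B_*|+|\hat\fb_*|\lesssim(1+|k|^2)^{-1}$ and $\mathcal I(B_*)=-\mathcal R/(4\pi)$. Moreover, the matrix $\mathrm ik\cdot\hat\fb_*$ is anti-Hermitian.
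\end{lemma}
\begin{proof}
The bounds follow from $\sC>0$ and $t^\top S=t^\top|k|^2/(1+|k|^2)$. Let $K=D^{-1/2}(I-\sC)D^{-1/2}$. By \eqref{OF},
\[
(Kp)_\alpha=\sum_\beta\frac{p_\alpha t_\beta^2-t_\alpha t_\beta p_\beta}{D_\alpha+D_\beta},\qquad\text{so that}\qquad |k|^2B_*t=-Kp .
\]
Since $D^{1/2}w=Dqt$, the definition of $p$ reads $(1+|k|^2)p=Dqt+DKp$. Therefore
\[
N:=|k|^2DB_*S+\frac{Dq\,tt^\top}{1+|k|^2}=|k|^2DB_*+pt^\top .
\]
By the definition of $B_*$,
\[
N-N^\top=|k|^2(DB_*+B_*D)+pt^\top-tp^\top=0 .
\]
As $k\cdot Pe=0$, we have $\mathrm ik\cdot\hat\fb_*=-\mathrm i(k\cdot e)N$, which is anti-Hermitian.

The symmetry of $N$ also gives $\tr(NB_*^\top)=0$. The bracket in \eqref{I} therefore equals
\[
\frac{t\cdot DqB_*t}{1+|k|^2}=-\frac{w\cdot(I-\sC)(|k|^2+\sC)^{-1}w}{|k|^2(1+|k|^2)}
=-\frac1{|k|^2}\,w\cdot\Big[\frac1{|k|^2+\sC}-\frac1{|k|^2+1}\Big]w .
\]
For $c>0$ we have $\int_0^\infty r^2[(r^2+c)^{-1}-(r^2+1)^{-1}]\dd r=\frac\pi2(1-\sqrt c)$. Integrating in polar coordinates gives $\mathcal I(B_*)=-\frac1{12\pi}w\cdot(I-\sC^{1/2})w$.
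\end{proof}

We next replace $\Gamma_*$ and $\fb_*$ by regular kernels. For an antisymmetric $6\times6$ matrix field $\A$ in the variables $(x,y)\in\R^3\times\R^3$, let $(\Div\A)_l=\sum_{m=1}^6\partial_m\A_{lm}$. This vector field is divergence-free. To a family $(\A_{\alpha\beta})$ of such fields, depending only on $x-y$, we associate kernels $Y'_{\alpha\beta}$, $Y''_{\alpha\beta}$, $b_{\alpha\beta}$ and $\fb_{\alpha\beta}$ with values in $\R^3$ by
\begin{equation}\label{defb}
\begin{gathered}
\Div\big[\A_{\alpha\beta}(x-y)\big]=(Y'_{\alpha\beta},Y''_{\alpha\beta})(x-y),\\
b_{\alpha\beta}(u)=Y'_{\alpha\beta}(u)+Y''_{\beta\alpha}(-u),\qquad\fb_{\alpha\beta}=\sqrt{c_\alpha c_\beta}\,b_{\alpha\beta}.
\end{gathered}
\end{equation}
For a matrix symbol $r$ with entries in $\mathbb C^3$, put $\|r\|_S^2=\sum_{l=1}^3\int\tr(r_lSr_l^*)\dk$.

\begin{lemma}\label{approx}
Let $\tau>0$. There exist $\chi\in C_c^\infty((0,\infty))$ and antisymmetric fields $\A_{\alpha\beta}\in C_c^\infty(\R^3\setminus\{0\})$ such that $B=\chi(|k|)B_*$ and $\hat\Gamma=\chi(|k|)\hat\Gamma_*$ satisfy
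\[
\Big|\mathcal I(B)+\frac{\mathcal R}{4\pi}\Big|\le\tau,\qquad\big\|\mathrm ik\,D(\hat\Gamma-\hat\Gamma_*)+(\hat\fb_*-\hat\fb)S^{-1}\big\|_S\le\tau .
\]
\end{lemma}
\begin{proof}
The terms involving $\chi$ are handled by dominated convergence and Lemma \ref{corr}. Let $b^*_{\alpha\beta}=(\fb_*)_{\alpha\beta}/\sqrt{c_\alpha c_\beta}$, and consider
\[
Y_{\alpha\beta}(x-y)=\tfrac12\big(b^*_{\alpha\beta}(x-y),\,b^*_{\beta\alpha}(y-x)\big).
\]
The last assertion of Lemma \ref{corr} says that this field is divergence-free in $(x,y)$. With $\mathbf k=(k,-k)$, it is therefore the divergence of the antisymmetric field with Fourier transform
\[
\hat\A^*_{\alpha\beta}=\frac{\hat Y_{\alpha\beta}\otimes\mathbf k-\mathbf k\otimes\hat Y_{\alpha\beta}}{\mathrm i|\mathbf k|^2}.
\]
The kernel associated with $\A^*$ by \eqref{defb} is $\fb_*$. Since $|\hat\A^*|\lesssim|k|^{-1}(1+|k|^2)^{-1}$, we have $\A^*\in H^1(\R^3)$. Furthermore,
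\[
\|(\hat\fb_*-\hat\fb)S^{-1}\|_S^2\lesssim\int|\hat\fb_*-\hat\fb|^2(1+|k|^{-2})\dd k\lesssim\|\A^*-\A\|^2_{H^1}.
\]
It remains to recall that $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1(\R^3)$.
\end{proof}

From now on $\tau$, $\chi$ and $\A$ are fixed.

\section{Estimates for the trial function}\label{s5}

Let $g_{\alpha\beta}=\Gamma_{\alpha\beta}/\sqrt{c_\alpha c_\beta}$. These are real Schwartz functions, with $g_{\alpha\beta}(x)=g_{\beta\alpha}(-x)$ and $g_{\alpha\alpha}=0$. Define
\[
f_0=\frac1{2n}\sum_{i,j}g_{\alpha_i\alpha_j}(x_i-x_j),\qquad G=qe+\nabla f_0 .
\]
Then $\nabla_if_0=F_{\alpha_i}(x_i)$, where
\begin{equation}\label{F}
F_\alpha=\frac1n\sum_\beta\nabla g_{\alpha\beta}*\tilde\omega_\beta,\qquad\sqrt{nc_\alpha}\,F_\alpha=(\nabla\Gamma*X)_\alpha .
\end{equation}
The field $F_\alpha$ is a tame gradient field of mean zero, with $[F_\alpha]<\infty$. It does not depend on the ions of species $\alpha$.

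\begin{proposition}\label{trial}
We have
\begin{gather}
(M'G)_\alpha\approx D_\alpha q_\alpha e+D_\alpha F_\alpha+(T^1*Q)e,\label{MG}\\
\langle G,M'G\rangle=\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha-\frac{\vartheta}{6\pi}+\mathcal I(B)+o(1),\label{en}\\
\langle G,T^0G\rangle=o(1).\label{IR}
\end{gather}
\end{proposition}
\begin{proof}
{\bf Step 1. The velocity.} Put $T'=T^1+T^2$. Since $|T^0(0)|\lesssim\eps\delta$, the diagonal block of $M'$ is a deterministic matrix $D'_\alpha=D_\alpha I+O(\eps\delta)$. Thus
\[
(M'qe)_\alpha=q_\alpha D'_\alpha e+u,\qquad u:=(T'*Q)e\approx(T^1*Q)e,
\]
by Lemma \ref{rules}(5). Next, adding an ion changes $F_\beta$ by $O(\eps)$, and $\sum_j|T'(x-x_j)|$ is tame. Hence
\[
(M'\nabla f_0)_\alpha\approx D_\alpha F_\alpha+\sum_\beta T'*(F_\beta\,\omega_\beta).
\]
The contribution of $T^2$ is $\approx0$ by Lemma \ref{rules}(3), since $n|T^2|$ is admissible with $L^1$ norm $O(\delta^2)$. For $T^1$, write $\omega_\beta=z_\beta\dd x+\tilde\omega_\beta$. We have $T^1*F_\beta=0$, because $P$ annihilates gradients, and $T^1*(F_\beta\tilde\omega_\beta)\approx0$ by Lemma \ref{rules}(4). Thus $(M'\nabla f_0)_\alpha\approx D_\alpha F_\alpha$, and \eqref{MG} follows.

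{\bf Step 2. The energy.} We expand $\langle G,M'G\rangle$ into three terms and evaluate them with \eqref{ip}, Lemma \ref{pot}, Lemma \ref{lin}(3) and Lemma \ref{rules}. The field $u$ does not depend on $\alpha$, and $\sum_\alpha c_\alpha q_\alpha=0$. Writing $\lambda_\alpha=1-q_\alpha\psi+O_{L^2}(\eps^{3/4})$, we get
\[
\langle qe,M'qe\rangle=\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha-n\E[\psi\,e\cdot u]+o(1),
\]
where
\[
n\E[\psi\,e\cdot u]=\vartheta\int\frac{e\cdot Pe}{|k|^2(1+|k|^2)}\dk+o(1)=\frac\vartheta{6\pi}+o(1).
\]
For the cross term, $\E F_\alpha=0$. Also $\E[F_\alpha\cdot u]=0$, since $F_\alpha$ is a gradient and $u$ is divergence-free. Therefore
\[
\langle\nabla f_0,M'qe\rangle=-n\sum_\alpha c_\alpha q_\alpha^2D_\alpha\E[\psi\,e\cdot F_\alpha]+o(1)=\int(k\cdot e)^2\,\frac{t\cdot DqBt}{1+|k|^2}\dk+o(1).
\]
Finally, by Step 1,
\[
\langle\nabla f_0,M'\nabla f_0\rangle=n\sum_\alpha c_\alpha D_\alpha\E|F_\alpha|^2+o(1)=\int(k\cdot e)^2|k|^2\tr(DBSB^\top)\dk+o(1).
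\]
Adding the first term, twice the second and the third gives \eqref{en}.

{\bf Step 3. The long waves.} It suffices to prove \eqref{IR} for $qe$ and for $\nabla f_0$ separately. Expanding \eqref{gauss} to second order gives $L^{-3}\hat v(k)\E|\hat Q(k)|^2\le1$. Hence
\[
\langle qe,T^0qe\rangle\le\vartheta L^{-3}\#\{k\in(2\pi/L)\mathbb Z^3:|k|\le2\delta\}\lesssim\delta^3 .
\]
The quantity $\langle\nabla f_0,T^0\nabla f_0\rangle$ is the mean $T^0$-energy per unit volume of the force density $\sum_\alpha F_\alpha\omega_\alpha$. We may subtract the gradient $\sum_\alpha z_\alpha F_\alpha$ from this density. We may also convolve it with the kernel $\varphi$ of $\theta(k/(2\delta))$, since this multiplier equals $1$ on the support of $\hat T^0$. As $\nabla g_{\beta\alpha}(-x)=-\nabla g_{\alpha\beta}(x)$,
\[
\varphi*\sum_\alpha F_\alpha\tilde\omega_\alpha(x)=\frac1{2n}\sum_{\alpha,\beta}\iint\nabla g_{\alpha\beta}(y-y')\big[\varphi(x-y)-\varphi(x-y')\big]\tilde\omega_\alpha(\mathrm dy)\tilde\omega_\beta(\mathrm dy').
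\]
The bracket equals $-\nabla_x\cdot\big[(y-y')\int_0^1\varphi(x-y'-\nu(y-y'))\dd\nu\big]$. So the right side is $n\nabla\cdot\Pi$, where the entries of the matrix field $\Pi$ are of the form in Lemma \ref{rules}(4). Since $|k|^2|\hat T^0|\lesssim n^{-1}$, we conclude that
\[
\langle\nabla f_0,T^0\nabla f_0\rangle\lesssim n\|\Pi\|_2^2\lesssim_\delta\eps^{1/2}. \qedhere
\]
\end{proof}

\section{Construction of divergence-free flows}\label{s6}

\subsection{Steering around the hard cores}
Let $\xi$ be a configuration satisfying the hard-core constraint. Join two of its ions if their distance is at most $4\fa$, and call the connected components \emph{clusters}. For a cluster $\mathcal K$ with $|\mathcal K|$ ions, set
\[
\chi_{\mathcal K}(y)=1-\prod_{x_j\in\mathcal K}\big(1-\theta((y-x_j)/\fa)\big).
\]
This function equals $1$ within distance $\fa$ of $\mathcal K$ and vanishes at distance greater than $2\fa$. Distinct clusters give disjoint supports. Only boundedly many factors differ from $1$ at any point, so $|\nabla\chi_{\mathcal K}|\lesssim\fa^{-1}$.

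\begin{lemma}\label{steer}
Let $\mathfrak K$ be a set of clusters, each with at most $L/(100\fa)$ ions. Let $Y=(Y',Y'')$ be a smooth divergence-free vector field in $(x,y)\in\T_L\times\T_L$. Then there is a smooth divergence-free field $\tilde Y$ with the following properties.
\begin{enumerate}
\item $\tilde Y=Y$ unless $y$ is within $2\fa$ of a cluster in $\mathfrak K$.
\item $\tilde Y=0$ if $y$ is within $\fa$ of a cluster in $\mathfrak K$.
\item If $y$ is within $2\fa$ of $\mathcal K\in\mathfrak K$, then
\[
|\tilde Y(x,y)|\lesssim|\mathcal K|\,\sup\big\{|Y(x,y')|:|y'-y|\le6\fa|\mathcal K|\big\}.
\]
\end{enumerate}
The construction commutes with translations.
\end{lemma}
\begin{proof}
We use the homotopy formula of the Poincar\'e lemma in the variable $y$. A neighborhood of $\mathcal K$ lies in a coordinate ball. Let $c$ be the barycenter of $\mathcal K$, put $y_\nu=c+\nu(y-c)$, and define
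\[
\mathbf p=\int_0^1\nu^2\,Y'(x,y_\nu)\dd\nu,\qquad \mathbf r=\int_0^1\nu\,Y''(x,y_\nu)\dd\nu,
\]
\[
\A_{\mathcal K}=\begin{pmatrix}0&\mathbf p\otimes(y-c)\\-(y-c)\otimes\mathbf p&\ \mathbf r\otimes(y-c)-(y-c)\otimes\mathbf r\end{pmatrix}.
\]
The first component of $\Div\A_{\mathcal K}$ is $3\mathbf p+(y-c)\cdot\nabla_y\mathbf p=Y'$. The second is
\[
2\mathbf r+(y-c)\cdot\nabla_y\mathbf r-(y-c)(\nabla_x\cdot\mathbf p+\nabla_y\cdot\mathbf r)=Y'',
\]
because $Y$ is divergence-free. Set
\[
\tilde Y=Y-\sum_{\mathcal K\in\mathfrak K}\Div(\chi_{\mathcal K}\A_{\mathcal K})=\Big(1-\sum_{\mathcal K}\chi_{\mathcal K}\Big)Y-\sum_{\mathcal K}\A_{\mathcal K}\nabla\chi_{\mathcal K}.
\]
The first expression shows that $\tilde Y$ is divergence-free. The second gives (1)--(3), since $|y-c|\le6\fa|\mathcal K|$ on the support of $\chi_{\mathcal K}$.
\end{proof}

Let $\mathfrak m(y,\xi)$ be the size of the cluster within distance $2\fa$ of $y$, with $\mathfrak m=0$ if there is none. There are $j^{j-1}$ rooted trees on $j$ labeled vertices, so Proposition \ref{SG} gives
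\begin{equation}\label{cluster}
\mu(\mathfrak m\ge j)\le\frac{j^{j-1}}{j!}(Cn\fa^3)^j\le(C\eps^2)^j,\qquad j\ge1.
\end{equation}
In particular $\mathfrak m\approx0$. In the same way, the probability that a cluster of at least $j$ ions meets a given unit ball is at most $Cn(C\eps^2)^{j-1}$.

\subsection{The one-ion flow}

\begin{proposition}\label{one}
There is a flow $J^0$ with $J^0_\alpha\approx D_\alpha q_\alpha e+D_\alpha q_\alpha^2\psi^1e$.
\end{proposition}
\begin{proof}
Suppose that every cluster of $\xi$ has at most $L/(100\fa)$ ions. Apply Lemma \ref{steer} to $Y=(0,e)$ and to all clusters. The result has the form $(0,e_\xi(y))$, where $e_\xi$ is divergence-free, vanishes within distance $\fa$ of $\xi$, and satisfies $|e_\xi-e|\lesssim\mathfrak m$. For the remaining $\xi$, whose probability tends to zero as $L\to\infty$, put $e_\xi=0$. Define
\[
J^0_\alpha(x,\omega)=D_\alpha q_\alpha\,e^{q_\alpha\psi(x,\omega)}\,e_\omega(x).
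\]
In \eqref{GNZ} the exponential cancels the insertion weight, and $e_\omega$ vanishes wherever insertion is forbidden. Hence
\[
L^3\langle J^0,\nabla f\rangle=\sum_\alpha z_\alpha D_\alpha q_\alpha\,\E\int_{\T_L}e_\omega(x)\cdot\nabla_xf\big(\omega\cup(x,\alpha)\big)\dd x=0 .
\]
The approximation follows from \eqref{cluster}, Lemma \ref{pot} and Lemma \ref{rules}(2),(5).
\end{proof}

\subsection{The two-ion flow}

\begin{proposition}\label{two}
With $b$ as in \eqref{defb}, there is a flow $J^1$ with
\[
J^1_\alpha\approx\frac1n\sum_\beta b_{\alpha\beta}*\big(\tilde\omega_\beta+z_\beta q_\beta\psi^1\big).
\]
\end{proposition}
\begin{proof}
{\bf Step 1. Construction.} Choose $r_0,R>0$ such that each $\A_{\alpha\beta}$ is supported in $\{r_0\le|u|\le R\}$. Call a cluster \emph{large} if it has at least four ions, and \emph{small} otherwise. Let $\zeta_\xi$ be the convolution of a fixed smooth probability density, supported in the unit ball, with the indicator of the points at distance at least $R+2$ from all large clusters of $\xi$. The field
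\[
\Div\big[\zeta_\xi(x)\,\A_{\alpha\beta}(x-y)\big]
\]
is divergence-free and bounded uniformly in $\xi$ and $\eps$. It vanishes if $x$ or $y$ is within distance $1$ of a large cluster, or if $|x-y|\notin[r_0,R]$.

Apply Lemma \ref{steer} to this field and to the small clusters, first in the variable $y$ and then in the variable $x$. Denote the result by $Y_{\alpha\beta,\xi}=(Y'_{\alpha\beta,\xi},Y''_{\alpha\beta,\xi})$. By property (3), it is uniformly bounded, and each application moves the support by at most $18\fa$ in the variable concerned and not at all in the other. Thus, for small $\eps$:
\begin{itemize}
\item[(a)] $Y_{\alpha\beta,\xi}(x,y)=0$ if $|x-y|\ge R+1$, or if adding ions at $x$ and $y$ to $\xi$ violates the hard-core constraint;
\item[(b)] $Y_{\alpha\beta,\xi}(x,y)=(Y'_{\alpha\beta},Y''_{\alpha\beta})(x-y)$, unless $x$ is within $R+3$ of a large cluster, or one of $x$, $y$ is within $2\fa$ of $\xi$.
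\end{itemize}
Put $b_{\alpha\beta,\xi}(x,y)=Y'_{\alpha\beta,\xi}(x,y)+Y''_{\beta\alpha,\xi}(y,x)$, and define
\[
J^1_i=\frac1n\sum_{j\ne i}e^{H(\omega)-H(\omega^{ij})}\,b_{\alpha_i\alpha_j,\omega^{ij}}(x_i,x_j).
\]
Exchanging $i$ and $j$ in the terms containing $Y''$, applying \eqref{GNZ} twice and using (a), we find
\[
L^3\langle J^1,\nabla f\rangle=\sum_{\alpha,\beta}\frac{z_\alpha z_\beta}n\,\E\iint Y_{\alpha\beta,\omega}(x,y)\cdot\nabla_{(x,y)}f\big(\omega\cup(x,\alpha)\cup(y,\beta)\big)\dd x\dd y=0 .
\]
So $J^1$ is a flow.

{\bf Step 2. Linearization.} The stationary field representing $J^1$ is $e^{q_\alpha\psi}Z_\alpha$, where
\[
Z_\alpha(x,\omega)=\frac1n\sum_je^{q_j\psi(x_j,\omega^j)}\,b_{\alpha\alpha_j,\omega^j}(x,x_j).
\]
By (a) and (b),
\[
\big|b_{\alpha\alpha_j,\omega^j}(x,x_j)-b_{\alpha\alpha_j}(x-x_j)\big|\lesssim\mathbf 1_{\{|x-x_j|\le R+1\}}\big(\mathbf 1_E(x,\omega)+\mathfrak m(x_j,\omega^j)\big).
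\]
Here $E$ is the event that $x$ is within $2\fa$ of $\omega$ or within $R+3$ of a large cluster of $\omega$. It has probability $O(\eps^2)$. By Lemma \ref{rules}(1)--(3) and \eqref{cluster}, we may therefore replace $b_{\alpha\alpha_j,\omega^j}(x,x_j)$ by $b_{\alpha\alpha_j}(x-x_j)$.

Next, $e^{q_\beta\psi}\approx1+q_\beta\psi^1$. By Lemma \ref{rules}(3), we may replace the exponential in $Z_\alpha$ by $1+q_j\psi^1(x_j,\omega^j)$. Since $\psi^1(x_j,\omega^j)-\psi^1(x_j,\omega)=O_\delta(\eps)$, we obtain
\[
Z_\alpha\approx\frac1n\sum_\beta b_{\alpha\beta}*\big[(1+q_\beta\psi^1)(z_\beta\dd x+\tilde\omega_\beta)\big].
\]
The constant term vanishes, because $b_{\alpha\beta}$ is a sum of derivatives of compactly supported functions. The term $n^{-1}b_{\alpha\beta}*(\psi^1\tilde\omega_\beta)$ is $\approx0$ by Lemma \ref{rules}(4). The two remaining terms are those in the statement. In particular $[Z_\alpha]<\infty$, so $e^{q_\alpha\psi}Z_\alpha\approx Z_\alpha$ by Lemma \ref{rules}(2).
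\end{proof}

\section{Proof of the limiting law}\label{s7}

\begin{theorem}\label{final}
Suppose that Assumptions (A1) and (A2) hold. In the units of Section \ref{s2},
\[
\lim_{\eps\to0}\ \limsup_{L\to\infty}\ \Big|\sigma_L-\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha+\frac{\mathcal R}{4\pi}+\frac{\vartheta}{6\pi}\Big|=0 .
\]
\end{theorem}
\begin{proof}
Let $J=J^0+J^1$. In $M'G-J$ the terms $D_\alpha q_\alpha e$ cancel. By \eqref{F}, \eqref{MG} and Propositions \ref{one} and \ref{two},
\[
\sqrt{c_\alpha}\,(M'G-J)_\alpha\approx n^{-1/2}(r_\delta*X)_\alpha,
\]
where $r_\delta$ is the Schwartz kernel with symbol
\[
\hat r_\delta=\mathrm ik\,D\hat\Gamma+m_\delta\,\frac{\vartheta\,(Pe)\,\mathbf st^\top-e\,Dq\,tt^\top}{|k|^2}-\hat\fb\Big(I+m_\delta\frac{tt^\top}{|k|^2}\Big).
\]
By \eqref{bstar} and dominated convergence, $\hat r_\delta$ converges in the norm $\|\cdot\|_S$, as $\delta\to0$, to
\[
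\mathrm ik\,D(\hat\Gamma-\hat\Gamma_*)+(\hat\fb_*-\hat\fb)S^{-1}.
\]
Hence \eqref{ip}, Lemma \ref{rules}(2), Lemma \ref{lin}(3) and Lemma \ref{approx} give
\[
\|M'G-J\|^2=\|\hat r_\delta\|_S^2+o(1)\le\tau^2+o(1).
\]
Insert this bound, \eqref{en} and \eqref{IR} in Lemma \ref{var}, and use Lemma \ref{approx} once more:
\[
\Big|\sigma_L-\sum_\alpha\rho_\alpha q_\alpha^2D_\alpha+\frac{\mathcal R}{4\pi}+\frac{\vartheta}{6\pi}\Big|\le\tau+\frac{\tau^2}d+o(1).
\]
The left side depends neither on $\delta$ nor on $\tau$, and $\tau>0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Divide the quantity in Theorem \ref{final} by $n=(4\pi\kappa\ell)^{-1}$. The ratios $\sigma_L/n$ and $\rho_\alpha/n$ become the ratios $\sigma_L/z$ and $\rho_\alpha/z$ in the original units. Moreover,
\[
\frac{\mathcal R}{4\pi n}=\kappa\ell\,\mathcal R,\qquad\frac{\vartheta}{6\pi n}=\frac{\kappa}{6\pi\eta},
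\]
and the error is $o(\kappa)$. The statement about $\rho_\alpha/z_\alpha$ is part of Lemma \ref{pot}.
\end{proof}

\end{document}
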